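# Discreteness of the $C^0$ flux group and $C^0$-continuity of flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed symplectic manifold we construct a canonical discrete subgroup $\Gamma_*\subset H^1(M;\mathbb R)$, modulo which flux is locally Lipschitz for the $C^0$ distance between symplectomorphisms. It contains the $C^0$ flux group and lies in the topological flux group, which sharpens a theorem of Buhovsky. We deduce that the group of symplectic homeomorphisms has a discrete flux group, and that every Hamiltonian image of the diagonal lying near the diagonal is exact. We also prove the homological Arnold conjecture for smooth $C^0$-limits of Hamiltonian diffeomorphisms.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected. Write $H^1=H^1(M;\mathbb R)$, with a fixed norm, and $B=\sum_j\dim H^j(M;\mathbb Q)$. Let $d$ be the uniform distance between maps of $M$. A bar denotes closure in $\mathrm{Homeo}(M)$.

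Flux identifies $\mathrm{Symp}_0/\mathrm{Ham}$ with $H^1/\Gamma$, where $\Gamma$ is the flux group [Ba]. Let $\Gamma_0\supset\Gamma$ be the group of fluxes of symplectic isotopies from the identity to elements of $\overline{\mathrm{Ham}}$. The $C^0$ flux conjecture says that $\Gamma_0=\Gamma$.

A loop $g$ of maps $M\to M$ based at the identity and a loop $\gamma$ in $M$ sweep out a torus $T_{g,\gamma}$. The flux of $g$ is the class $\gamma\mapsto\langle[\omega],T_{g,\gamma}\rangle$. These fluxes form a group $\Gamma_{\rm top}$. Loops with contractible orbits give a subgroup $\Gamma^e_{\rm top}$. Loops with $\langle c_1,T_{g,\gamma}\rangle=0$ for all $\gamma$ give a subgroup $\Gamma^c_{\rm top}$.

### Previous results

- Ono [O] proved that $\Gamma$ is discrete.
- Lalonde, McDuff and Polterovich [LMP] proved that $\Gamma_0\subset\Gamma_{\rm top}$ if $M$ is Lefschetz.
- Buhovsky [Bu] proved that $\Gamma_0\subset\Gamma_{\rm top}+\operatorname{cl}(\Gamma^e_{\rm top})$ for every $M$, and that flux is $C^0$-continuous on *paths*. This upper bound can be all of $H^1\neq0$ (Section 6).
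- Atallah, Chassé, Leclercq and Shelukhin [ACLS] proved that Hamiltonian images of a Lagrangian lying in a small Weinstein neighbourhood of it are exact, under rationality and topological hypotheses. They showed that this fails for certain irrational tori.
- Work in progress of Atallah and Shelukhin, announced in [ACLS, AMW], shows that the graph of a $C^0$-small Hamiltonian diffeomorphism is exact near the diagonal, for every $M$. It also gives further cases of the conjecture and some instances of $C^0$-continuity of flux.

### Results

Let $X=(M\times M,\Omega=-\omega\oplus\omega)$, with diagonal $\Delta$. Let $\mathcal E$ be the set of $f\in\mathrm{Symp}(M)$ whose graph is Hamiltonian isotopic in $X$ to an exact Lagrangian in a Weinstein neighbourhood of $\Delta$. This set does not depend on the neighbourhood. Let $\Gamma_*$ be the set of fluxes of symplectic isotopies from the identity to elements of $\mathcal E$.

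**Theorem A.** *The set $\mathcal E$ is a $C^0$-closed subgroup of $\mathrm{Symp}(M)$ containing $\mathrm{Ham}(M)$. The set $\Gamma_*$ is a discrete subgroup of $H^1$, and*
$$\Gamma\subset\Gamma_0\subset\Gamma_*\subset\Gamma^c_{\rm top}\subset\Gamma_{\rm top}.$$

**Theorem B.** *The following hold for every closed connected $(M,\omega)$.*

1. *There are $\varepsilon,C>0$ such that the fluxes of $g,g'\in\mathrm{Symp}_0$ are at distance at most $C\,d(g,g')$ in $H^1/\Gamma_*$ whenever $d(g,g')<\varepsilon$. Hence flux extends to a continuous homomorphism from $\overline{\mathrm{Symp}_0}$ onto the $b_1(M)$-dimensional Lie group $H^1/\Gamma_*$, vanishing on $\overline{\mathrm{Ham}}$.*
2. *The flux of every loop in the group $\overline{\mathrm{Symp}}$ of symplectic homeomorphisms lies in $\Gamma_*$. So the flux group of $\overline{\mathrm{Symp}}$ is discrete.*
3. *There is a Weinstein neighbourhood of $\Delta$ in which every Lagrangian that is Hamiltonian isotopic to $\Delta$ in $X$ is exact.*
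4. *Every nondegenerate $f\in\mathcal E$ has at least $B$ fixed points. This includes every nondegenerate symplectomorphism in $\overline{\mathrm{Ham}}$.*

**Corollary C.** *In each case below $\Gamma_*=\Gamma$. So $\mathrm{Flux}:\mathrm{Symp}_0\to H^1/\Gamma$ is $C^0$-continuous, and the $C^0$ flux conjecture holds.*

1. *$[\omega]$ is a real multiple of $c_1$.*
2. *$[\omega]$ is a real multiple of $c_1$ on $\pi_2(M)$, and either $\chi(M)\ne0$ or the centre of $\pi_1(M)$ is torsion.*
3. *$M$ is Lefschetz and $c_1^n\neq0$.*
4. *$\Gamma$ has rank $b_1(M)$ and $\Gamma^c_{\rm top}/\Gamma$ is torsion-free.*

### What is new

Theorem A removes the closure term from Buhovsky's bound and replaces $\Gamma_{\rm top}$ by a discrete subgroup. The announced exactness result of Atallah and Shelukhin also implies that $\Gamma_0$ is discrete and lies in $\Gamma_{\rm top}$. We claim no priority for those two consequences, although we know of no written proof. Corollary C may also overlap with their work.

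To our knowledge, the discreteness of the larger group $\Gamma_*$ and all four parts of Theorem B are new in this generality. Parts 1 and 2 require control of arbitrarily long products of $C^0$-small maps that need not be Hamiltonian. Part 3 contains the announced exactness result as the special case of graphs.

We do not prove the full $C^0$ flux conjecture. The remaining quotient $\Gamma_0/\Gamma$ is finitely generated, of rank at most $b_1(M)-\operatorname{rank}\Gamma$.

As in [O], the final contradiction compares Betti numbers with Novikov Betti numbers. The difficulty is that a Hamiltonian image of $\Delta$ carries a bounding cochain whose energy has no a priori lower bound, so its Floer homology cannot be estimated locally. We overcome this by first showing that $\Gamma_*$ is a finitely generated group. Each of its elements is then reached using finitely many fixed symplectomorphisms, with a fibrewise shrinking between consecutive steps. This gives an energy gap independent of the number of steps.

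We use the Lagrangian Floer theory of [FOOO1, FOOO2], which rests on Kuranishi structures. The facts needed are stated in Section 3.

## 2. The group $\mathcal E$

Fix a Morse function $h$ on $M$. Choose closed forms $\alpha_a$ representing $a\in H^1$, linear in $a$ and vanishing on a fixed neighbourhood of the critical points of $h$. Let $\phi_a$ be the time-one map of the vector field $V$ with $\iota_V\omega=\alpha_a$, and put $\Phi_a=\mathrm{id}\times\phi_a$.

Recall that $\mathrm{Ham}$ is normal in $\mathrm{Symp}$. Modulo $\mathrm{Ham}$, we have $\phi_a\phi_{a'}=\phi_{a+a'}$, and $\phi_a$ commutes with every symplectomorphism homotopic to the identity. Membership of $\mathcal E$ depends only on the coset modulo $\mathrm{Ham}$, so
$$\Gamma_*=\{a:\phi_a\in\mathcal E\}.$$

Let $\pi:T^*M\to M$ be the projection, $\lambda$ the Liouville form, and $D_r=\{|p|\le r\}$. After rescaling the norm, identify $(D_5,d\lambda)$ with a Weinstein neighbourhood $D$ of $\Delta$. The maps $\pi,\mathrm{pr}_1,\mathrm{pr}_2:D\to M$ agree on $\Delta$, so they are homotopic.

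Call a closed Lagrangian $L\subset T^*M$ *nearby* if $\pi|_L$ is a homotopy equivalence. Its *class* $a(L)\in H^1$ is defined by $[\lambda|_L]=\pi^*a(L)$. A *local move* is the time-one map of a Hamiltonian isotopy of $X$ supported in the interior of $D_3$. We use three elementary facts.

**(E1)** A disc in $T^*M$ with boundary on a nearby $L$ has zero area, since $\pi_2(T^*M,L)=0$.

**(E2)** There is $\delta_0\in(0,1)$ such that, for $|a|<\delta_0$ and nearby $L\subset D_1$, the Lagrangian $\Phi_a(L)$ lies in $D_2$ and is nearby, of class $a(L)+a$. Indeed, the flux $\mathrm{pr}_2^*a$ of $\Phi_{ta}$ restricts to $\pi^*a$ on $D$.

**(E3)** Let $L\subset D_2$ be nearby, and let $\beta$ be a closed form in the class $a(L)$ with $|\beta|\le1$. Then $K=L-\beta$ is exact. The Lagrangians $\beta+sK$, for $0<s\le1$, lie in $D_2$ and have constant class. They therefore form an exact isotopy, and each is the image of $L$ under a local move.

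By (E3), exact Lagrangians can be shrunk into any neighbourhood of $\Delta$. Two primitives of $\Omega$ vanishing on $\Delta$ differ by an exact form near $\Delta$. Hence $\mathcal E$ does not depend on the Weinstein neighbourhood.

We also use the following theorems about a closed connected exact Lagrangian $K\subset T^*M$.

**(N1)** There is a Lipschitz function $u$ on $M$ with $du(x)\in K$ for almost every $x$ [AOS, Theorem 1.2].

**(N2)** $K$ is nearby and has zero Maslov class. Give it any relative spin structure with background class $\pi^*w_2(M)$. Then, in the exact Fukaya category over $\mathbb Z$, it is isomorphic up to shift to the zero section $Z$ with a rank one local system $\xi:\pi_1(M)\to\{\pm1\}$. See [A] and [K], building on [FSS], and also [AK].

The next estimate is known in closely related forms [MO, ACLS].

**Lemma 1.** *There is $C_0$ such that $|a(L)|\le C_0\rho$ for every nearby $L\subset D_\rho$.*

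*Proof.* Put $a=a(L)$ and apply (N1) to $L-\alpha_a$. Then $|\alpha_a+du|\le\rho$ almost everywhere. For a closed $(2n-1)$-form $\theta$,
$$\Big|\int_M\alpha_a\wedge\theta\Big|=\Big|\int_M(\alpha_a+du)\wedge\theta\Big|\le C_\theta\,\rho .$$
Poincaré duality finishes the proof. ∎

Say that $\Theta\in\mathrm{Symp}(X)$ *represents* $f$ if $\Theta\in\mathrm{Ham}(X)\cdot(\mathrm{id}\times f)$ and $\Theta(\Delta)$ is an exact Lagrangian in the interior of $D_1$. Thus $f\in\mathcal E$ exactly when $f$ has a representative. In that case $f$ is homotopic to the identity, because $\mathrm{pr}_1\simeq\mathrm{pr}_2$ on $D$.

**Lemma 2.** *$\mathcal E$ is a group containing $\mathrm{Ham}$. Hence $\Gamma_*$ is a group containing $\Gamma$.*

*Proof.* The identity represents every Hamiltonian diffeomorphism.

Let $\Theta,\Theta'$ represent $f,f'$. Choose $r>0$ with $\Theta(D_r)\subset\operatorname{int}D_1$. The form $\Theta^*\lambda-\lambda$ is closed on $D_r$ and exact on $\Delta$, hence exact on $D_r$. So $\Theta$ takes exact Lagrangians in $D_r$ to exact Lagrangians. By (E3), a local move $S$ takes $\Theta'(\Delta)$ to an exact Lagrangian in $D_r$. Then
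$$\Theta S\Theta'\ \text{ represents }\ ff'.\tag{1}$$

The swap $(x,y)\mapsto(y,x)$ is anti-symplectic and fixes $\Delta$ pointwise. It therefore normalises $\mathrm{Ham}(X)$ and preserves exactness near $\Delta$. It takes the graph of $f$ to that of $f^{-1}$, so $f^{-1}\in\mathcal E$. ∎

**Lemma 3.** *$\Gamma_*\subset\Gamma^c_{\rm top}$. In particular, $\Gamma_*$ is finitely generated.*

*Proof.* Let $\Theta$ represent $\phi_a$. There is a symplectic isotopy $\Theta_t$, $0\le t\le1$, from the identity to $\Theta$, with flux $\mathrm{pr}_2^*a$. Write $\Theta_t(x,x)=(u_t(x),w_t(x))$. Continue this homotopy for $1\le t\le2$ by contracting the cotangent fibres, so that $u_2=w_2$. The path $w_t$ followed by the reverse of $u_t$ is a loop $g$ of maps of $M$, based at the identity.

For a loop $\gamma$, the cylinder $(u_t\gamma,w_t\gamma)$ has boundary on $\Delta$. Its two components glue to the torus $T_{g,\gamma}$. So its area is $\langle[\omega],T_{g,\gamma}\rangle$, and its Maslov index is $2\langle c_1,T_{g,\gamma}\rangle$.

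The part $t\le1$ has area $a(\gamma)$, and the part $t\ge1$ has area zero by exactness. Thus $g$ has flux $a$.

The boundary condition $T\Delta$ extends to a Lagrangian subbundle over the whole cylinder. For $t\le1$, use $d\Theta_t(T\Delta)$. For $t\ge1$, an extension exists because both $\Theta(\Delta)$ and $\Delta$ have zero Maslov class in $T^*M$, by (N2). So the Maslov index is zero, and $a\in\Gamma^c_{\rm top}$.

Finally, $\Gamma_{\rm top}$ lies in the finitely generated abelian group $\operatorname{Hom}\big(H_1(M;\mathbb Z),\,\omega(H_2(M;\mathbb Z))\big)$. ∎

## 3. Global and local Floer homology

Let $\Lambda=\{\sum c_iT^{e_i}:c_i\in\mathbb Q,\ e_i\to+\infty\}$ be the Novikov field. Let $v$ be its valuation and $\Lambda_0=\{v\ge0\}$. We set the grading variable of [FOOO1] equal to $1$.

### Floer theory in $X$

Fix a compatible almost complex structure $J$ on $X$. A *brane* $(L,b)$ is a closed Lagrangian with a relative spin structure and a bounding cochain $b$ for $J$. By definition $v(b)>0$. We write $HF$ for Floer cohomology over $\Lambda$.

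**(F1) The diagonal.** There is a brane $(\Delta,b_0)$ with $\dim HF((\Delta,b_0),(\Delta,b_0))=B$ [FOOO2, Theorem 1.9].

**(F2) Transport** [FOOO1, Theorems A, B, G and §4.6]. A symplectomorphism $\Psi$ takes $(L,b)$ to a brane $(\Psi L,\Psi_*b)$, functorially up to gauge equivalence. Floer cohomology depends only on gauge classes. It is unchanged when $\Psi$ is applied to both branes, and when either brane is moved by a Hamiltonian isotopy.

Given any path of compatible structures from $\Psi_*J$ to $J$, the construction gives a representative
$$\Psi_*b=\sum_{k,\mu}T^{\Omega(\mu)}\,\mathfrak f_{k,\mu}(b,\dots,b),\qquad \mathfrak f_{0,0}=0.$$
Each nonzero $\mu$ that occurs is a sum of classes of nonconstant discs on $\Psi L$ and spheres, holomorphic for structures on the path. If all such curves have area at least $E$, it follows that
$$v(\Psi_*b)\ge\min(v(b),E).\tag{2}$$
Taking $\Psi=\mathrm{id}$ covers changes of auxiliary perturbation data.

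**(F3) The differential** [FOOO1, §§3.7, 5.1]. For transverse branes, the Floer complex is the free $\Lambda_0$-module on the intersection points. Its differential counts stable strips, with weight $T^{\rm area}$ and with insertions of the bounding cochains. Terms with an insertion of $b$ are divisible by $T^{v(b)}$. A moduli space consisting of finitely many regular unbroken strips, without bubbles or insertions, contributes its ordinary signed count.

All our branes are images of $(\Delta,b_0)$ under symplectomorphisms homotopic to the identity. They share a background class, which restricts to $\pi^*w_2(M)$ on $D$. Relative spin structures are carried along Hamiltonian isotopies.

### Floer theory in $T^*M$

Let $L,L'$ be nearby Lagrangians with relative spin structures. We also allow one of them to be a cotangent fibre. Write $H_{\rm loc}(L,L')$ for the cohomology of their Floer complex in $T^*M$ over $\Lambda_0$, with weights $T^{\rm area}$ and no bounding cochains.

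There is no bubbling, by (E1), so this is classical Floer theory. It does not depend on the tame almost complex structure, subject to the usual conditions at infinity, and it has associative, unital triangle products. Non-transverse pairs are handled by small Hamiltonian perturbations, which change the exponents below by arbitrarily small amounts.

The *torsion exponent* of $H_{\rm loc}$ is the least $\tau\ge0$ such that $T^\tau$ kills its torsion submodule.

**Lemma 4.** *Let $\partial,\partial'$ be differentials on a finitely generated free $\Lambda_0$-module, with $\partial'\equiv\partial \pmod{T^E}$. If $H(\partial)$ has torsion exponent less than $E$, then $\operatorname{rank}H(\partial')\le\operatorname{rank}H(\partial)$.*

*Proof.* The torsion of $H(\partial)$ equals that of $\operatorname{coker}\partial$. So the Smith normal form of $\partial$ is $\operatorname{diag}(T^{e_1},\dots,T^{e_r},0,\dots,0)$, with all $e_i<E$. In the same bases, the leading $r\times r$ block of $\partial'$ is $\operatorname{diag}(T^{e_i})(I+R)$, where the entries of $R$ have positive valuation. This block is invertible over $\Lambda$, so $\operatorname{rank}\partial'\ge r$. ∎

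**Lemma 5.** *Let $\mathcal J$ be a compact family of compatible structures on $X$ containing $J$. The following hold for every sufficiently small $\hbar>0$.*

1. *Let $\Psi$ be a local move, or a symplectomorphism such that $\Psi_*J$ is joined to $J$ by a path in $\mathcal J$. Let $(L,b)$ be a brane such that $v(b)\ge\hbar$ and $\Psi L\subset D_2$ is nearby. Then $\Psi_*b$ has a representative of valuation at least $\hbar$.*
2. *Let $(L,b),(L',b')$ be transverse nearby branes in $D_2$ with $v(b),v(b')\ge\hbar$. If $H_{\rm loc}(L,L')$ has torsion exponent less than $\hbar$, then*
$$\dim HF((L,b),(L',b'))\le\operatorname{rank}H_{\rm loc}(L,L').$$

*Proof.* Let $A=\{3\le|p|\le4\}$. By the monotonicity lemma, we can choose $\hbar$ below the areas of the following curves:

- nonconstant spheres holomorphic for a member of $\mathcal J$;
- curves that cross $A$, have no boundary in $A$, and are holomorphic there for a member of $\mathcal J$.

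For part 1, use the given path in $\mathcal J$. If $\Psi$ is a local move generated by $\Psi_t$, use $(\Psi_t)_*J$ instead. The latter structures equal $J$ on $A$ and have the same sphere areas as $J$. By (E1), a nonconstant holomorphic disc on $\Psi L$ must leave $D$, so it crosses $A$. Now apply (2).

For part 2, choose a generic family $J_t$ that equals $J$ outside $D_3$ and for $t=0,1$. Extend its restriction to $D$ over $T^*M$. In both $X$ and $T^*M$, a stable strip of area less than $\hbar$ lies in $D_4$, and so has no bubbles. These strips are regular, and they are the same in the two manifolds. By (F3), the global and local differentials agree modulo $T^\hbar$. Apply Lemma 4. ∎

## 4. Discreteness of $\Gamma_*$

### Step 1. A uniform energy gap

By Lemmas 2 and 3, there are $a_1,\dots,a_m$ that generate $\Gamma_*$ as a monoid. Choose representatives $\Theta_i$ of $\phi_{a_i}$, and paths of compatible structures from $(\Theta_i)_*J$ to $J$. Let $\mathcal J$ consist of these paths and the structures $(\Phi_a)_*J$ with $|a|\le1$. This family is compact. Fix $\hbar\le v(b_0)$ as in Lemma 5.

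We claim that, for every $c\in\Gamma_*$, the map $\phi_c$ has a representative $\Theta$ with $v(\Theta_*b_0)\ge\hbar$, for a suitable cochain in the gauge class. For $c=0$, take the identity. If $\Theta$ works for $c$, then by (1) some $\Theta_iS\Theta$ represents $\phi_{c+a_i}$, where $S$ is a local move. Lemma 5(1), applied first to $S$ and then to $\Theta_i$, preserves the bound. The claim follows by induction.

Now let $a\in\Gamma_*$ with $|a|<\delta_0$, and take such a $\Theta$ for $c=-a$. Then $\Phi_a\Theta$ is Hamiltonian. By (E2) and Lemma 5(1), we obtain:

> **(∗)** For every $a\in\Gamma_*$ with $|a|<\delta_0$, there is a Hamiltonian image $(L_a,b_a)$ of the brane $(\Delta,b_0)$ such that $L_a\subset D_2$ is nearby of class $a$, and $v(b_a)\ge\hbar$.

### Step 2. A model computation

Write $Z_\beta$ for the graph of a closed form $\beta$.

**Lemma 6.** *For every sufficiently small $\eta>0$ there is $\delta>0$ with the following property. If $0<|c|<2\delta$, then $H_{\rm loc}(Z,Z_{\eta\,dh+\alpha_c})$ has rank less than $B$ and torsion exponent less than $\hbar/2$.*

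*Proof.* Fix a regular family of almost complex structures for the exact pair $(Z,Z_{dh})$. There are finitely many rigid strips. Fibrewise scaling by $\eta$ multiplies their areas by $\eta$. So for small $\eta$, the rigid strips of $(Z,Z_{\eta\,dh})$ have total area less than $\hbar/4$.

We use Fukaya's trick. Choose a compactly supported function $\kappa$ on $T^*M$ that vanishes on $Z$ and equals $1$ on the part of $Z_{\eta\,dh}$ over the supports of the forms $\alpha_c$. For small $c$, the map
$$(x,p)\mapsto(x,\,p+\kappa(x,p)\,\alpha_c(x))$$
is a diffeomorphism $C^1$-close to the identity. It fixes $Z$, takes $Z_{\eta\,dh}$ to $Z_{\eta\,dh+\alpha_c}$, and pushes our almost complex structures forward to tame ones.

The new pair therefore has the same rigid strips, with the same signs. By Stokes' theorem, each area changes by the integral of $\alpha_c$ along the projection of the boundary arc on the graph. Choose $\delta$ so that the total area stays below $\hbar/2$.

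Every monomial in a minor of the differential is a product of weights of distinct strips. So every nonzero minor has valuation less than $\hbar/2$. The sum of the exponents in the Smith normal form is the valuation of such a minor. This proves the torsion bound.

Over $\Lambda$, after rescaling generators, the complex is the Floer complex of $(Z,Z_{\eta\,dh})$ twisted by the local system $\rho(\gamma)=T^{\pm c(\gamma)}$. It computes $H^*(M;\Lambda_\rho)$. Its matrix entries are finite sums, and setting $T=1$ gives a graded complex computing $H^*(M;\mathbb Q)$. Specialisation cannot increase the rank of a matrix, so
$$\dim H^j(M;\Lambda_\rho)\le\dim H^j(M;\mathbb Q)\quad\text{for every } j.$$
For $j=0$ the inequality is strict, because $\rho$ is nontrivial. ∎

Fix $\eta$ and $\delta\le\delta_0$ as in Lemma 6, so small that $|\eta\,dh|+|\alpha_a|\le1$ whenever $|a|<\delta$.

### Step 3. Two branes with the same local system

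Suppose that $\Gamma_*$ is not discrete. Then it has infinitely many elements $a$ with $0<|a|<\delta$. For each of them, (N2) assigns a local system in the finite set $\operatorname{Hom}(\pi_1M,\{\pm1\})$ to the exact Lagrangian $L_a-\alpha_a$. Choose $a\neq a'$ with the same local system $\xi$, and put
$$\beta=\alpha_a,\qquad\beta'=\alpha_{a'}+\eta\,dh,\qquad K=L_a-\beta,\qquad K'=L_{a'}-\beta'.$$
Translation by $\eta\,dh$ is Hamiltonian, so both $K$ and $K'$ are isomorphic to $(Z,\xi)$, up to shift. For $0<s\le1$, set
$$P_s=\beta+sK,\qquad P'_s=\beta'+sK'.$$

By (∗), (E3) and Lemma 5(1), both $P_s$ and $P'_s$ underlie Hamiltonian images of $(\Delta,b_0)$ whose bounding cochains have valuation at least $\hbar$. With these cochains, (F1) and (F2) give
$$\dim HF(P_s,P'_s)=B.\tag{3}$$

### Step 4. The local estimate

We compare $H_{\rm loc}(P_s,P'_s)$ with the model by multiplication maps, as in [KS].

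For exact Lagrangians, area weights can be removed by rescaling generators. Clearing denominators in the isomorphism $K\cong(Z,\xi)$ therefore gives classes
$$x\in H_{\rm loc}((Z,\xi),K),\qquad y\in H_{\rm loc}(K,(Z,\xi))$$
whose two products are $T^e$ times the units, for some $e\ge0$. Scale the fibres by $s$ and translate by $\beta$. This gives such classes between $(Z_\beta,\xi)$ and $P_s$, with exponent $se$. In the same way we get classes between $(Z_{\beta'},\xi)$ and $P'_s$, with exponent $se'$.

Multiplication by these classes gives maps in both directions between $H_{\rm loc}(P_s,P'_s)$ and
$$W=H_{\rm loc}((Z_\beta,\xi),(Z_{\beta'},\xi)).$$
Both composites equal $T^{s(e+e')}$, up to sign. Hence the two modules have the same rank, and their torsion exponents differ by at most $s(e+e')$.

The two copies of $\xi$ cancel in $W$, since the boundary of a strip projects to a contractible loop in $M$. Translation by $-\beta$ then identifies $W$ with $H_{\rm loc}(Z,Z_{\eta\,dh+\alpha_{a'-a}})$.

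By Lemma 6, for small $s$ the module $H_{\rm loc}(P_s,P'_s)$ has rank less than $B$ and torsion exponent less than $\hbar$. These inequalities, the bounds on the cochains, and (3) all persist after a small local move that makes the pair transverse. Lemma 5(2) now gives $\dim HF(P_s,P'_s)<B$, contradicting (3).

Thus $\Gamma_*$ is discrete. ∎

## 5. Proofs of the remaining statements

If $f\in\mathrm{Symp}$ is sufficiently $C^0$-small, its graph is nearby and lies in $D_\rho$ with $\rho=O(d(f,\mathrm{id}))$. Let $\ell(f)$ be its class. By (E2), the graph of $\phi_{-\ell(f)}f$ is exact. Together with Lemma 1, this gives $\varepsilon,C>0$ such that
$$d(f,\mathrm{id})<\varepsilon\quad\Longrightarrow\quad f\in\phi_{\ell(f)}\,\mathcal E\ \text{ and }\ |\ell(f)|\le C\,d(f,\mathrm{id}).\tag{4}$$

**End of the proof of Theorem A.** Let $f_i\in\mathcal E$ converge uniformly to $f\in\mathrm{Symp}$. Applying (4) to $ff_i^{-1}$ gives $f\in\phi_{c_i}\mathcal E$ with $c_i\to0$. Hence $c_i-c_j\in\Gamma_*$. By discreteness, $c_i$ is eventually constant, and so eventually zero. Thus $f\in\mathcal E$.

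So $\mathcal E$ is closed. It therefore contains $\overline{\mathrm{Ham}}\cap\mathrm{Symp}$, and $\Gamma_0\subset\Gamma_*$. The other assertions are Lemmas 2 and 3 and Section 4. ∎

**Proof of B(1).** Put $f=g'g^{-1}$, so that $d(f,\mathrm{id})=d(g,g')$. By (4), the flux of $f$ equals $\ell(f)$ modulo $\Gamma_*$. This proves the estimate. The quotient $H^1/\Gamma_*$ is complete, so the uniformly continuous flux homomorphism extends to the closure. The extension vanishes on $\overline{\mathrm{Ham}}$ by continuity. ∎

**Proof of B(2).** Subdivide the loop finely, and approximate its values at the subdivision points by symplectomorphisms $g_0=\mathrm{id},g_1,\dots,g_k=\mathrm{id}$. We may assume that each $f_j=g_jg_{j-1}^{-1}$ satisfies (4).

Let $f_j^t(x)$ be the shortest geodesic from $x$ to $f_j(x)$. The concatenation of the paths $f_j^t\circ g_{j-1}$ is uniformly close to the given loop. It is therefore homotopic to it as a loop of maps.

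Stokes' theorem, applied to the cylinder $(\gamma,f_j^t\gamma)$ in $D$, shows that $f_j^t\gamma$ sweeps area $\ell(f_j)(\gamma)$. Each $g_j$ is homotopic to the identity, so the loop has flux $a=\sum_j\ell(f_j)$.

Write $f_j=\phi_{\ell(f_j)}e_j$ with $e_j\in\mathcal E$. Modulo $\mathrm{Ham}$,
$$\mathrm{id}=f_k\cdots f_1=\phi_a\,e_k\cdots e_1 .$$
Hence $\phi_a\in\mathcal E$, that is, $a\in\Gamma_*$. ∎

**Proof of B(3).** Let $L=\Theta(\Delta)\subset D_\rho$ with $\Theta\in\mathrm{Ham}(X)$. Since $\pi\Theta|_\Delta\simeq\mathrm{pr}_1\Theta|_\Delta\simeq\mathrm{id}$, the Lagrangian $L$ is nearby. Its class $a$ satisfies $|a|\le C_0\rho$.

For small $\rho$, the Lagrangian $\Phi_{-a}(L)$ is exact by (E2). It is Hamiltonian isotopic to the graph of $\phi_{-a}$, so $a\in\Gamma_*$. By discreteness, $a=0$ once $\rho$ is below a threshold independent of $L$. ∎

**Proof of B(4).** Let $x_1,\dots,x_k$ be the fixed points of $f$, and let $G$ be its graph, which is transverse to $\Delta$. With $b=(\mathrm{id}\times f)_*b_0$, the brane $(G,b)$ has self-Floer cohomology of dimension $B$.

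Choose the Weinstein neighbourhood so that $G\cap D$ is the union of the cotangent discs over the points $x_i$. Since $f\in\mathcal E$, the brane $(G,b)$ has a Hamiltonian image $(K,b')$ with $K\subset D_1$ exact and transverse to $G$.

Choose a new $\hbar\le\min(v(b),v(b'))$ as in Lemma 5, with $\mathcal J=\{J\}$. By monotonicity with Lagrangian boundary conditions, we may also assume that $J$-curves crossing the shell $A$ with boundary on $G$ have area at least $\hbar$.

By (E3) and Lemma 5(1), each $sK$ with $0<s\le1$ carries a transported cochain of valuation at least $\hbar$, and $\dim HF(G,sK)=B$. As in the proof of Lemma 5(2), the differential agrees modulo $T^\hbar$ with the one computing
$$\bigoplus_{i=1}^k H_{\rm loc}(T^*_{x_i}M,\,sK).$$
Each summand has rank one, by (N2). By scaling, its torsion exponent is $s$ times the value for $s=1$. For small $s$, Lemma 4 gives $B\le k$. ∎

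**Proof of Corollary C.** In the first three cases we show that $\Gamma^c_{\rm top}=0$. Let $g$ be a loop of maps with flux $a$, such that $c_1$ vanishes on every $T_{g,\gamma}$.

Case 1 is immediate.

In case 2, the orbits of $g$ are central in $\pi_1(M)$, and they are contractible if $\chi(M)\ne0$ [Got]. So some multiple of $g$ has contractible orbits. Its tori represent spherical classes, and therefore $a=0$.

In case 3, the map $S^1\times M\to M$ given by $g$ defines a derivation $\partial_g$ of degree $-1$ on $H^*(M;\mathbb R)$, with $\partial_g[\omega]=a$ and $\partial_gc_1=0$. Since $c_1^n$ spans $H^{2n}(M;\mathbb R)$, we get $0=\partial_g[\omega]^n=n\,a\cup[\omega]^{n-1}$. The Lefschetz condition says that $\cup[\omega]^{n-1}$ is injective on $H^1$, so $a=0$.

In case 4, discreteness makes $\Gamma_*/\Gamma$ a finite subgroup of a torsion-free group, so it is trivial. ∎

## 6. An example where the earlier bound is vacuous

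We construct $M$ with $\operatorname{cl}(\Gamma^e_{\rm top})=H^1\cong\mathbb R$.

By [Gom, Theorem 6.2], there are closed symplectic $4$-manifolds with $\pi_1=\mathbb Z$, $c_1^2=0$ and arbitrarily large Euler characteristic. For these, $b_2-|\sigma|=\chi/3$, where $\sigma$ is the signature. Take one with $b_2-|\sigma|\ge6$. By [HT], it is homeomorphic to $(S^1\times S^3)\#N$ with $N$ simply connected. By [F], $N$ has an $S^2\times S^2$ summand. Let $A_1,A_2$ be its two factor spheres. Perturb $\omega$ so that their areas are rationally independent.

The manifold $M$ is obtained from $N$ by removing two balls and gluing the resulting boundaries. Keep one ball fixed and let the centre of the other run over $A_i$, using a trivialisation of the tangent bundle along $A_i$. This gives an $M$-bundle over $S^2$.

The two sections of $S^2\times N$ traced by the centres differ in homology by $[A_i]$, and the gluing identifies their push-offs. So $[A_i]$ vanishes in the total space. By the Wang sequence, $[A_i]=[T_{g,\gamma}]$ for the clutching loop $g$ and some loop $\gamma$. Since $[A_i]$ is primitive, $\gamma$ generates $H_1(M;\mathbb Z)$. The orbits of $g$ are contractible because $\chi\neq0$.

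Thus $\Gamma^e_{\rm top}$ contains the dense subgroup $\mathbb Z\,\omega(A_1)+\mathbb Z\,\omega(A_2)$ of $H^1\cong\mathbb R$. For this manifold, the bound of [Bu] allows $\mathrm{Ham}$ to be $C^0$-dense in $\mathrm{Symp}_0$. Theorem B(1) gives a continuous homomorphism from $\overline{\mathrm{Symp}_0}$ onto a line or a circle that vanishes on $\overline{\mathrm{Ham}}$.
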